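\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\F}{\mathbb F_3}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\title{Cap sets larger than $5^{n/2}$, and an exponential\\ improvement of the Naslund--Sawin sunflower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\F^n$ contains a cap set of size $2.2368^n>5^{n/2}$ for all large $n$. The best previous base was $2.2292$. The new one also exceeds $124^{1/6}=2.2330\ldots$, the conjectured limit of Edel's construction. The proof needs no computer search or certificate. We also prove that a family of subsets of an $n$-set with no three-petal sunflower has at most $(n+1)\,1.851^n$ members. This improves the base $3/2^{2/3}=1.8898\ldots$ of Naslund and Sawin.
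\end{abstract}

\section{Introduction}

A \emph{cap} is a subset of $\F^n$ in which $x+y+z=0$ implies $x=y=z$. Let $r_3(n)$ be the largest size of a cap in $\F^n$. Products of caps are caps, so
\[
\Lambda=\lim_{n\to\infty}r_3(n)^{1/n}=\sup_n r_3(n)^{1/n}
\]
exists. Its value is the main open question about caps. The best upper bound is $\Lambda<2.756$, due to Ellenberg and Gijswijt \cite{EG}. The lower bounds have developed as follows.

\begin{center}
\begin{tabular}{ll}
\toprule
Calderbank--Fishburn (1994) \cite{CF} & $2.2101$\\
Edel (2004) \cite{Edel} & $2.2173$\\
Tyrrell (2023) \cite{Tyr} & $2.2180$\\
Romera-Paredes et al.\ (FunSearch, 2024) \cite{Fun} & $2.2202$\\
Zhai et al.; Naslund (announced), both as reported in \cite{Lu} & $2.2203$; $2.22175$\\
Lu (November 2026) \cite{Lu} & $2.2292$\\
\bottomrule
\end{tabular}
\end{center}

The bounds in \cite{Edel,Tyr,Fun} combine caps of sizes $12,112,112$ in $\F^6$ by means of \emph{admissible sets}. Admissible sets of the largest conceivable size would give $124^{1/6}=2.2330\ldots$ \cite{Edel,Tyr}, but Pebody \cite{Peb} showed that they do not exist for all parameters. Our first theorem passes this value.

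\begin{theorem}\label{thm:cap}
$\Lambda>2.2368$. In particular, $r_3(n)>5^{n/2}$ for all sufficiently large $n$.
\end{theorem}

Three distinct sets form a \emph{sunflower} if their pairwise intersections are equal. Let $s(n)$ be the largest size of a sunflower-free family of subsets of $\{1,\dots,n\}$, and let $\mu=\limsup s(n)^{1/n}$. Estimating $s(n)$ is a problem of Erd\H os and Szemer\'edi \cite{ES}, closely tied to the cap set problem \cite{ASU}. It is known that $\mu\ge1.551$ \cite{DEGKM}. Naslund and Sawin \cite{NS} proved that $\mu\le3/2^{2/3}=1.8898\ldots$ and that $\mu\le\sqrt{1+\Lambda}$. To our knowledge their bound on $s(n)$ has since been improved only by a polynomial factor \cite{AN}; see also the recent account in \cite{BHL}. We improve both of their inequalities.

\begin{theorem}\label{thm:sun}
For every $n\ge1$ we have $s(n)\le(n+1)\,1.851^n$, so $\mu\le1.851$. Moreover, $\mu\le(1+\Lambda)/2$.
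\end{theorem}

Neither constant is determined here, and we do not improve the upper bound on $\Lambda$.

\paragraph{The idea of Theorem~\ref{thm:cap}.}
Edel's construction starts from three caps $Z,A,A'$ such that none of $Z+Z+A$, $Z+Z+A'$, $Z+A+A'$ contains $0$. We keep these three conditions but let $A$ and $A'$ contain many lines. Our sets come from Holden's $1104$-cap in $\F^9$ \cite{Hol}, which has layers of sizes $512,80,512$. Deleting one coordinate from the outer layers gives sets $A,A'\subseteq\F^7$ of size $352$. The key fact (Proposition~\ref{prop:seven}) is that the three conditions survive this deletion for a $12$-point section $Z$ of the middle layer.

The same seven coordinates can therefore serve two independent sunflower-free families. The first family forces three collinear points to agree on which blocks of coordinates lie in $Z$, $A$ or $A'$. The second then removes the lines inside the product of the copies of $A$ and $A'$.

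Several ingredients are borrowed. Lu \cite{Lu} combines sunflower-free families with the projection of the $512$-cap, and also pools coordinates after a first stage has synchronized them. The gluing lemma, and in essence the family to which we apply it, go back to Deuber, Erd\H os, Gunderson, Kostochka and Meyer \cite{DEGKM}. The staircase in Lemma~\ref{lem:stair} is a version of Edel's recursively admissible set \cite{Edel}. We prove everything that we use.

\paragraph{The idea of Theorem~\ref{thm:sun}.}
Naslund and Sawin attach one diagonal entry of a tensor to each member of the family. We attach a large block instead, in the spirit of the fractional Haemers bound \cite{BC}, using a form of the Coppersmith--Winograd tensor \cite{CW}. This gives a strong bound for families of small sets, and averaging over links transfers it to sets of every size. The proof, in Section~\ref{sec:sun}, uses only the definitions at the start of Section~\ref{sec:strict}.

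\section{Strict families}\label{sec:strict}

A \emph{witness} for three sets is an element that lies in exactly two of them. Call a family \emph{strict} if any three of its members that are not all equal have a witness; repetitions are allowed. Equivalently, the family is a sunflower-free antichain. The \emph{zero set} of a vector is the set of coordinates where it vanishes. The link with caps is the following observation.
\begin{equation}\label{eq:basic}
\parbox{0.85\textwidth}{If $x+y+z=0$ in $\F^d$, then the zero sets of $x,y,z$ have no witness. If moreover these zero sets are equal, then $x=y=z$.}
\end{equation}

A \emph{slot} is a pair $(T,O)$ of subsets of an $\F$-vector space with $0\notin T+T+O$. The simplest example is the \emph{scalar slot} $(\{0\},\{\pm1\})$ in $\F$.

\begin{lemma}\label{lem:sub}
Let $\cF$ be a strict family on a set $I$, and let $(T_i,O_i)$ be a slot for each $i\in I$. For $X\in\cF$, let $\Pi(X)$ be the product over $i\in I$ whose $i$th factor is $T_i$ if $i\in X$ and $O_i$ otherwise. If $0\in\Pi(X_1)+\Pi(X_2)+\Pi(X_3)$, then $X_1=X_2=X_3$. Hence the sets $\Pi(X)$ are disjoint, and their union is a cap if all $T_i$ and $O_i$ are caps.
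\end{lemma}

\begin{proof}
A witness $i$ for $X_1,X_2,X_3$ would give $0\in T_i+T_i+O_i$. Disjointness follows because $x+x+x=0$ for every $x$.
\end{proof}

We use the classical design on $\{1,\dots,6\}$ and its complement:
\begin{align*}
\cD&=\{123,124,135,146,156,236,245,256,345,346\},\\
\cD'&=\{456,356,246,235,234,145,136,134,126,125\}.
\end{align*}
The two families are disjoint and each consists of the complements of the members of the other. So each is intersecting. Each is also strict. Indeed, every pair of points lies in only two of its triples, and a sunflower of triples whose common intersection has at most one point needs at least seven points.

Let $\cB$ be the following family of $27$ subsets of $\{1,\dots,6,a,b\}$. Its members are of four types:
\[
D\cup\{a\}\ \ (D\in\cD),\qquad D'\cup\{b\}\ \ (D'\in\cD'),\qquad
\text{the $5$-subsets of }\{1,\dots,6\},\qquad \{a,b\}.
\]

\begin{lemma}\label{lem:B}
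The family $\cB$ is strict.
\end{lemma}

\begin{proof}
The members of any one type form a strict family. Suppose that three members, not all of one type, have no witness. The type of a member is determined by its intersection with $\{a,b\}$.

Suppose that one of the three is $\{a,b\}$. As neither $a$ nor $b$ is a witness, the other two have a common type, which is one of the first three. They then share a point of $\{1,\dots,6\}$, and that point is a witness.

So $\{a,b\}$ does not occur. Neither of the first two types occurs exactly twice, since $a$ and $b$ are not witnesses. Two cases remain. If there are two $5$-subsets, they share at least four points, and one of these lies outside the third member. If the members are $D\cup\{a\}$, $D'\cup\{b\}$ and a $5$-subset, then $|D\triangle D'|\ge2$, so the $5$-subset contains a point of $D\triangle D'$. In both cases we have found a witness.
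\end{proof}

\begin{lemma}[Gluing; cf.\ \cite{DEGKM}]\label{lem:glue}
Let $\cF,\cG$ be strict families on disjoint sets $I,J$, and let $i\in I$, $j\in J$. Consider the pairs $(X,Y)\in\cF\times\cG$ for which exactly one of $i\in X$ and $j\in Y$ holds. The corresponding sets $(X\cup Y)\setminus\{i,j\}$ are distinct and form a strict family.
\end{lemma}

\begin{proof}
Take three such pairs $(X_k,Y_k)$ whose sets have no witness. It suffices to show that the pairs are equal. If $i$ lies in $s$ of the $X_k$, then $j$ lies in $3-s$ of the $Y_k$. One of these two numbers differs from $2$, and by symmetry we may assume $s\ne2$. Then the $X_k$ have no witness, so they are equal and $s\in\{0,3\}$. Now $3-s\ne2$, so the $Y_k$ are equal too.
\end{proof}

For $t,o>0$, let $\rho(t,o)$ be the largest eigenvalue of
\[
M(t,o)=\begin{pmatrix}
5t^2o^3+10t^4o & 5t^3o^2+2t^5\\
10t^2o^3 & 10t^3o^2+o^5
\end{pmatrix}.
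\]
The function $\rho$ is homogeneous of degree $5$ and increasing in each variable.

\begin{proposition}\label{prop:chain}
For every $n\ge1$ there is a strict family $\cF_n$ on a set of $5n$ \emph{main} points and $n+2$ \emph{auxiliary} points with the following property. Define the weight of a member as a product over all points. A main point contributes $t$ if present and $o$ if absent. An auxiliary point contributes $1$ if present and $2$ if absent. Then, for all $t,o>0$, the total weight of $\cF_n$ is at least $\rho(t,o)^n$.
\end{proposition}

\begin{proof}
Take $n$ copies of $\cB$. For $1\le k<n$, use Lemma~\ref{lem:glue} to glue the point $a$ of copy $k$ to the point $6$ of copy $k+1$. The members of the resulting strict family correspond bijectively to the sequences $(X_1,\dots,X_n)\in\cB^n$ in which $6\in X_{k+1}$ if and only if $a\notin X_k$. The main points are the copies of $1,\dots,5$. The auxiliary points are the $n$ copies of $b$ and two end points, namely the first $6$ and the last $a$.

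Each of $\cD,\cD'$ has five triples containing $6$ and five avoiding it. So the contributions of the points $1,\dots,5,b$, summed over the members $X$ of $\cB$, are as follows.
\[
\begin{array}{c|cc}
 & 6\in X & 6\notin X\\ \hline
a\notin X & 5t^2o^3+2\cdot5t^4o & 5t^3o^2+2\cdot t^5\\
a\in X & 2\cdot5t^2o^3 & 2\cdot5t^3o^2+o^5
\end{array}
\]
This is $M(t,o)$. The end points contribute at least $1$. Hence the total weight is at least the sum of the entries of $M(t,o)^n$, which is at least $\rho(t,o)^n$.
\end{proof}

We need two values of $\rho$. The largest eigenvalue of a positive matrix $\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$ exceeds $x$ whenever $(x-p)(x-s)<qr$. We have
\[
M(5,6)=\begin{pmatrix}64500&28750\\54000&52776\end{pmatrix},\qquad
M(0.765,1)\ge\begin{pmatrix}6.351&2.7624\\5.8522&5.4769\end{pmatrix}\ \text{entrywise}.
\]
Since $33973\cdot45697=1552464181<28750\cdot54000$ and $3.607\cdot4.4811<16.164<2.7624\cdot5.8522$,
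\begin{equation}\label{eq:rho}
\rho(5,6)>98473,\qquad \rho(0.765,1)>9.958.
\end{equation}

\section{A configuration in dimension seven}

\begin{proposition}\label{prop:seven}
There are caps $T,O,T',O',Z\subseteq\F^7$ with $|T|=|T'|=160$, $|O|=|O'|=192$ and $|Z|=12$ such that, writing $A=T\cup O$ and $A'=T'\cup O'$,
\begin{enumerate}
\item[(i)] $(T,O)$ and $(T',O')$ are slots;
\item[(ii)] $0\notin Z+Z+A$ and $0\notin Z+Z+A'$;
\item[(iii)] $0\notin Z+A+A'$.
\end{enumerate}
\end{proposition}

Part (i) follows from Holden's reflection lift \cite{Hol}, whose proof we include. Parts (ii) and (iii) are what allow the second stage of our construction.

\begin{proof}
Write $[J]$ for the set of vectors with support exactly $J$, and $\wt(v)$ for the size of the support of $v$.

\emph{Two Hill caps.} Let $H\subseteq\F^6$ consist of the vectors with support in $\cD$, together with the vectors in $\{\pm1\}^6$ whose coordinates have product $1$. Define $H'$ in the same way from $\cD'$, again with product $1$.

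Both sets are caps. Indeed, suppose that three points of $H$ sum to zero. Their zero sets lie in $\cD'\cup\{\emptyset\}$ and have no witness. If none or all of them are empty, the points are equal by \eqref{eq:basic}. Exactly one cannot be empty, since $\cD'$ is intersecting. If exactly two are empty, those two points are opposite in exactly three coordinates, so their products differ, which is impossible. The same argument applies to $H'$.

\emph{Their fibres.} For $q\in\F^2$ let $H_q=\{v\in\F^4:(v,q)\in H\}$, and define $H'_q$ likewise. These are caps, and $H_q=H_{-q}$, $H'_q=H'_{-q}$. Let $Q_\pm$ be the set of vectors in $\{\pm1\}^4$ with product $\pm1$. The fibres are:
\[
\begin{array}{c|l|l}
q & \qquad H_q & \qquad H'_q\\ \hline
(0,0) & C=[123]\cup[124] & C'=[134]\cup[234]\\
(1,0) & S_0=[13]\cup[24]\cup[34] & S_0'=[12]\cup[14]\cup[23]\\
(0,1) & S_1=[14]\cup[23]\cup[34] & S_1'=[12]\cup[13]\cup[24]\\
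(1,1) & S_2=[1]\cup[2]\cup Q_+ & S_2'=[3]\cup[4]\cup Q_+\\
(1,-1) & S_3=[1]\cup[2]\cup Q_- & S_3'=[3]\cup[4]\cup Q_-
\end{array}
\]
The sets $C,C'$ have $16$ points, the others have $12$, and all are closed under negation. Any three of the four nonzero vectors $q$ listed sum to zero after a suitable choice of signs. Since $H$ is a cap, it follows that
\begin{equation}\label{eq:fib}
0\notin C+S_i+S_i,\qquad 0\notin S_i+S_j+S_k\quad(i,j,k\text{ distinct}).
\end{equation}
The same holds for the primed fibres.

\emph{The five sets.} Partition $\F^3$ into $\{0\}$, $E=[1]\cup[2]\cup[3]$, and
\[
F_0=[123],\qquad F_1=[23],\qquad F_2=[13],\qquad F_3=[12].
\]
In $\F^3\times\F^4$, with points written $(z,v)$, put
\begin{align*}
T&=(\{0\}\times C)\cup(F_1\times S_1)\cup(F_2\times S_2)\cup(F_3\times S_3),\\
O&=(E\times C)\cup(F_0\times S_0),\\
Z&=\{(0,v):\wt(v)=1\}\cup(F_1\times\{0\}).
\end{align*}
Define $T',O'$ in the same way from the primed fibres. The sizes are $16+3\cdot48=160$, $96+96=192$ and $8+4=12$. All five sets are closed under negation.

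The two parts of $Z$ are caps. A triple with exactly one point in the first part has a sum with $v\ne0$. A triple with exactly one point in the second part has a sum with $z\ne0$. So $Z$ is a cap.

\emph{Proof of (i).} Add a coordinate $z_0$ and let $L=(\{\pm1\}\times T)\cup(\{0\}\times O)$. Call $(z_0,z_1,z_2,z_3)$ the address of a point of $L$. Either the zero set of the address has three elements and $v\in C$, or it is a singleton $\{i\}$ and $v\in S_i$.

Three subsets of $\{0,1,2,3\}$ of odd size have no witness only in the following cases: they are equal; they are three distinct singletons; or they are two equal singletons and a triple. For three points of $L$ summing to zero, \eqref{eq:fib} excludes the last two cases. In the first case the addresses coincide by \eqref{eq:basic}, and then the points coincide because the fibres are caps. So $L$ is a cap. Therefore its sections $T$ and $O$ are caps. Taking $z_0=1,-1,0$ shows that $0\notin T+T+O$. The same argument applies to $T',O'$.

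\emph{Proof of (ii).} Every point $(z,v)$ of $Z+Z$ satisfies one of
\[
z=0\text{ and }\wt(v)\le2;\qquad z\in F_1\text{ and }\wt(v)=1;\qquad v=0.
\]
On the other hand, a point of $A\cup A'=-(A\cup A')$ has $\wt(v)=3$ if $z=0$, has $\wt(v)=2$ if $z\in F_1$, and never has $v=0$.

\emph{Proof of (iii).} Suppose that $(z,v)\in A$ and $(z',v')\in A'$ have their sum in $-Z=Z$. There are two cases.

Suppose first that $z+z'=0$ and $\wt(v+v')=1$. Then $z,z'$ lie in the same part of our partition of $\F^3$, so $v,v'$ come from the same row of the table. Their supports differ in at most one position. By the table, this forces $v,v'\in Q_+$ or $v,v'\in Q_-$. But then $\wt(v+v')=1$ says that $v,v'$ are opposite in exactly three coordinates. So their products differ, a contradiction.

Suppose next that $z+z'\in F_1$ and $v+v'=0$. Then the fibres containing $v$ and $v'$ intersect. By the table, the only intersecting pairs are
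\[
(S_0,S_1'),\qquad(S_1,S_0'),\qquad(S_2,S_2'),\qquad(S_3,S_3').
\]
For the first two pairs, $z+z'\in F_0+F_1$ has nonzero first coordinate. For the third, $z+z'\in F_2+F_2$ has zero second coordinate. For the fourth, $z+z'\in F_3+F_3$ has zero third coordinate. Each conclusion contradicts $z+z'\in F_1=[23]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cap}}

Put $\lambda=32^5\cdot98473$. By \eqref{eq:rho}, $\rho(160,192)>\lambda$. We first find large caps in products of $A$ and $A'$, at the price of some extra coordinates.

\begin{lemma}\label{lem:inner}
Let $A_1,\dots,A_N\in\{A,A'\}$ and $k=\lfloor N/5\rfloor$. Then $A_1\times\dots\times A_N\times\F^{k+2}$ contains a cap of size at least $\lambda^k$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Apply Lemma~\ref{lem:sub} to $\cF_k$. At the $i$th main point use the slot $(T,O)$ if $A_i=A$, and $(T',O')$ if $A_i=A'$. At the auxiliary points use the scalar slot. By Proposition~\ref{prop:chain}, the resulting cap has size at least $\rho(160,192)^k$. Fix any point in each of the remaining $N-5k$ factors.
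\end{proof}

Next we build a slot out of $Z,A,A'$. In $\F\times(\F^7)^6=\F^{43}$, define
\begin{align*}
R_0&=\{0\}\times(A')^6,\\
R_j&=\{\pm1\}\times A^{j-1}\times Z\times(A')^{6-j}\qquad(1\le j\le6),\\
R_7&=\{\pm1\}\times A^6.
\end{align*}

\begin{lemma}\label{lem:stair}
The pair $(R_0\cup\dots\cup R_6,\ R_7)$ is a slot. Moreover, if $i,j,k\le6$ and $0\in R_i+R_j+R_k$, then $i=j=k$.
\end{lemma}

\begin{proof}
Both statements follow if we show that $0\notin R_i+R_j+R_k$ whenever $0\le i\le j\le k\le7$, $i<k$ and $j\le6$. If $j=0$, the first coordinates are $0,0,\pm1$, which do not sum to zero. If $j\ge1$, look at the $j$th copy of $\F^7$. There $R_j$ has the factor $Z$. The set $R_i$ has the factor $Z$ if $i=j$ and $A'$ if $i<j$. The set $R_k$ has the factor $Z$ if $k=j$ and $A$ if $k>j$. Since $i<k$, the three factors are not all $Z$, so Proposition~\ref{prop:seven}(ii) or (iii) applies.
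\end{proof}

Let $c=2.2368$, and suppose for a contradiction that $\Lambda\le c$. Then $r_3(d)\le c^d$ for every $d$. Put
\[
V=(\lambda/c)^{1/5}.
\]
Since $98473/c<44100<8.49^5$, we have $1<V<32\cdot8.49=271.68$. Hence $72/V>0.265$.

\paragraph{The first stage.}
Fix $n\ge1$. Place the slot of Lemma~\ref{lem:stair} at each main point of $\cF_n$, and the scalar slot at each auxiliary point. The total dimension is
\[
d=43\cdot5n+n+2=216n+2.
\]
A \emph{cell} is specified by a member $X\in\cF_n$ together with an index $j\in\{0,\dots,6\}$ for each main point in $X$. As a subset of $\F^d$, it is the product $\Pi(X)$ with each factor $R_0\cup\dots\cup R_6$ replaced by the chosen $R_j$. By Lemmas~\ref{lem:sub} and~\ref{lem:stair},
\begin{equation}\label{eq:cells}
0\in K_1+K_2+K_3\ \text{ for cells }K_1,K_2,K_3\quad\Longrightarrow\quad K_1=K_2=K_3.
\end{equation}
In particular, distinct cells are disjoint.

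Each cell $K$ is a product of copies of $A$, $A'$ and the caps $\{0\}$, $\{\pm1\}$, $Z$. Let $N(K)\le30n$ be the number of factors $A$ or $A'$, and let $P(K)$ be the product of the sizes of the other factors. Give $K$ the weight $P(K)V^{N(K)}$. A main point in $X$ contributes $V^6$ if $j=0$, and $24V^5$ for each of the six other values of $j$. A main point outside $X$ contributes $2V^6$. By Proposition~\ref{prop:chain} and \eqref{eq:rho},
\begin{equation}\label{eq:lower}
\begin{split}
\sum_K P(K)V^{N(K)}&\ge\rho\bigl(V^6+144V^5,\,2V^6\bigr)^n\\
&=\Bigl(32V^{30}\rho\bigl(\tfrac12+\tfrac{72}{V},1\bigr)\Bigr)^n
\ge\bigl(32\cdot9.958\cdot V^{30}\bigr)^n.
\end{split}
\end{equation}

\paragraph{The second stage.}
Fix $N$ and put $k=\lfloor N/5\rfloor$. For each cell $K$ with $N(K)=N$, Lemma~\ref{lem:inner} gives a cap of size at least $P(K)\lambda^k$ inside $K\times\F^{k+2}$. By \eqref{eq:cells}, these caps are disjoint and their union is a cap in $\F^{d+k+2}$. Therefore
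\[
\sum_{K:\,N(K)=N}P(K)\lambda^k\le c^{d+k+2}.
\]
We have $V^N\le V^{5k+4}=V^4\lambda^k/c^k$. Summing over $N$ gives
\begin{equation}\label{eq:upper}
\sum_K P(K)V^{N(K)}\le(30n+1)\,V^4c^{216n+4}.
\end{equation}

Compare \eqref{eq:lower} with \eqref{eq:upper}, take $n$th roots, and let $n\to\infty$. Since $V^{30}=\lambda^6/c^6$, we obtain
\[
c^{222}\ge318.656\,\lambda^6.
\]
But $\ln c<0.805047$, $\ln318.656>5.7641$ and $\ln\lambda>28.8262$. So the logarithm of the left side is less than $178.7205$, while that of the right side is more than $178.7213$. This contradiction proves $\Lambda>2.2368$. Finally, $2.2368^2>5$. \qed

\section{Proof of Theorem~\ref{thm:sun}}\label{sec:sun}

An \emph{$(n,k)$-family} is a strict family on $n$ points whose members all have size $n-k$. Call a pair of real numbers $\beta,\gamma>1$ \emph{valid} if
\[
|\cG|\,\beta^k\le\gamma^n\qquad\text{for all $n,k$ and every $(n,k)$-family $\cG$.}
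\]

\begin{lemma}\label{lem:link}
If $(\beta,\gamma)$ is valid, then $s(n)\le(n+1)\bigl(1+\frac{\gamma-1}{\beta}\bigr)^n$.
\end{lemma}

\begin{proof}
The members of size $n-k$ in a sunflower-free family form an $(n,k)$-family $\cG$. For $S\subseteq\{1,\dots,n\}$, the link $\cG_S=\{X\setminus S:S\subseteq X\in\cG\}$ is empty or is an $(n-|S|,k)$-family. So $|\cG_S|\beta^k\le\gamma^{n-|S|}$. By the binomial theorem,
\[
|\cG|\beta^n=\beta^k\sum_{X\in\cG}\sum_{S\subseteq X}(\beta-1)^{|S|}
=\sum_S(\beta-1)^{|S|}\,|\cG_S|\beta^k\le(\beta-1+\gamma)^n.
\]
Now sum over the $n+1$ values of $k$.
\end{proof}

By \eqref{eq:basic}, the vectors of $\F^n$ whose zero sets lie in an $(n,k)$-family $\cG$ form a cap of size $|\cG|2^k$. So $(2,\Lambda)$ is valid, and Lemma~\ref{lem:link} gives $\mu\le(1+\Lambda)/2$. Together with \cite{EG}, this already yields $\mu<1.878$. To do better we use a larger alphabet.

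The \emph{slice rank} of a function $f:\Omega^3\to\mathbb Q$ is the least number of functions of the forms $g(x)h(y,z)$, $g(y)h(x,z)$, $g(z)h(x,y)$ that sum to $f$. We need the following special case of a result of Sawin and Tao \cite{ST}.

\begin{lemma}\label{lem:slice}
Let $\Omega\subseteq\mathbb Z^n$ be finite and let $f:\Omega^3\to\mathbb Q$. Suppose that every triple in the support of $f$ satisfies $x+y+z=0$. Suppose also that there is a $\Delta\ge1$ such that each element of $\Omega$ occurs in each of the three positions in exactly $\Delta$ triples of the support. Then $f$ has slice rank at least $|\Omega|$.
\end{lemma}

\begin{proof}
Take a decomposition of $f$ with $r$ terms. Let $U_1,U_2,U_3$ be the spans of the one-variable factors of the three kinds, so that $\sum_i\dim U_i\le r$. Order $\mathbb Z^n$ lexicographically. Let $L_i$ be the set of points that occur as the largest point in the support of a nonzero member of $U_i$. Then $|L_i|\le\dim U_i$.

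If $x\notin L_i$, then every $g\in U_i$ that vanishes at all $x'>x$ also vanishes at $x$. So some functional $g\mapsto g(x)+\sum_{x'>x}c_{x'}g(x')$ annihilates $U_i$.

Suppose that a triple $(x,y,z)$ in the support has $x\notin L_1$, $y\notin L_2$ and $z\notin L_3$. The tensor product of the three corresponding functionals annihilates each term of the decomposition. But its value on $f$ is $f(x,y,z)\ne0$, because every other triple involved has a lexicographically positive sum and so lies outside the support. This is a contradiction. Hence each of the $\Delta|\Omega|$ triples in the support has its $i$th entry in $L_i$ for some $i$, and $\Delta|\Omega|\le\Delta\sum_i|L_i|\le\Delta r$.
\end{proof}

\begin{proposition}\label{prop:valid}
The pair $\beta=(243/4)^{1/3}$, $\gamma=10009/2304$ is valid.
\end{proposition}

\begin{proof}
Let $\Sigma=\{-4,0,1,2,3\}\subseteq\mathbb Z$. Write $\delta_j$ for the indicator function of $j\in\Sigma$, and put $u=\delta_0+\delta_{-4}$. Define $\Phi:\Sigma^3\to\mathbb Q$ by
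\begin{align*}
\Phi(x,y,z)={}&u(x)u(y)u(z)\bigl(2-\delta_0(x)-\delta_0(y)-\delta_0(z)\bigr)\\
&+\sum_{j=1}^3\bigl(u(x)\delta_j(y)\delta_{4-j}(z)+\delta_j(x)u(y)\delta_{4-j}(z)+\delta_j(x)\delta_{4-j}(y)u(z)\bigr).
\end{align*}
Up to permutation, the support of $\Phi$ consists of the triples
\begin{equation}\label{eq:supp}
(0,0,0),\quad(0,-4,-4),\quad(0,j,4-j),\quad(-4,-4,-4),\quad(-4,j,4-j),
\end{equation}
where $j\in\{1,2,3\}$. None of them has exactly two zeros.

Let $\cG$ be an $(n,3m)$-family. Let $\Omega$ be the set of words in $\Sigma^n$ whose zero set lies in $\cG$ and which have exactly $m$ entries equal to $-4$. Then
\[
|\Omega|=|\cG|\binom{3m}{m}3^{2m}.
\]
Define $f(x,y,z)=\prod_{i=1}^n\Phi(x_i,y_i,z_i)$ on $\Omega^3$.

\emph{Lower bound on the slice rank.} Suppose that $f(x,y,z)\ne0$. The zero sets of $x,y,z$ have no witness, so they are equal. By \eqref{eq:supp}, each of the other $3m$ coordinates carries at least one entry $-4$. The three words have $3m$ such entries in all, so each of these coordinates carries exactly one. Thus $(x,y,z)\in\Omega^3$ lies in the support of $f$ if and only if every coordinate is $(0,0,0)$ or a permutation of some $(-4,j,4-j)$. In particular, $x+y+z=0$ on the support.

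Given $x$, such a triple is determined by two choices: which $m$ of the $2m$ positive positions of $x$ have $y_i=-4$, and the values $y_i\in\{1,2,3\}$ at the $m$ positions where $x_i=-4$. So $x$ occurs in the first position in exactly $\binom{2m}{m}3^m$ triples. By symmetry the same holds for the other two positions. By Lemma~\ref{lem:slice}, the slice rank of $f$ is at least $|\Omega|$.

\emph{Upper bound on the slice rank.} Give $u$ degree $0$, give $\delta_1,\delta_2,\delta_3$ degree $1$, and give $\delta_0$ degree $2$. Since $u\delta_0=\delta_0$, the function $\Phi$ is a linear combination of products $g_1(x)g_2(y)g_3(z)$ of these five functions with total degree at most $2$.

Call a product $\prod_{i=1}^n g_i(x_i)$ of these functions a monomial, and let its degree be the sum of the degrees of the $g_i$. On expanding $f$, each term is a multiple of a product of monomials in $x$, $y$ and $z$, one of which has degree at most $2n/3$. Group the terms according to such a monomial. For $0<\sigma\le1$, the number of monomials of degree at most $2n/3$ is at most $\sigma^{-2n/3}(1+3\sigma+\sigma^2)^n$. For $\sigma=27/64$ this equals $\gamma^n$. So the slice rank of $f$ is at most $3\gamma^n$.

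We have shown that every $(n,3m)$-family $\cG$ satisfies
\begin{equation}\label{eq:raw}
|\cG|\binom{3m}{m}9^m\le3\gamma^n.
\end{equation}
Now let $\cG$ be any $(n,k)$-family. Take $3\ell$ copies of $\cG$ on disjoint ground sets, and form all unions of one member from each copy. This gives a $(3\ell n,3\ell k)$-family of size $|\cG|^{3\ell}$. Apply \eqref{eq:raw} with $m=\ell k$, take $3\ell$th roots, and let $\ell\to\infty$. Since $\bigl(\binom{3m}{m}9^m\bigr)^{1/m}\to243/4$, we obtain $|\cG|\beta^k\le\gamma^n$.
\end{proof}

In Proposition~\ref{prop:valid} we have $\beta>3.931$ and $\gamma<4.3442$. So
\[
1+\frac{\gamma-1}{\beta}<1+\frac{3.3442}{3.931}<1.851,
\]
and Lemma~\ref{lem:link} completes the proof of Theorem~\ref{thm:sun}. \qed

\end{document}
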